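\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\sg}{\sigma}
\newcommand{\con}{^{\smallfrown}}
\newcommand{\sss}{\mathcal{S}}
\newcommand{\ccc}{\mathcal{C}}
\newcommand{\ppp}{\mathcal{P}}
\newcommand{\xxx}{\mathcal{X}}
\newcommand{\ff}{\mathbf{f}}

\begin{document}

\title[Inside separable Rosenthal compacta]{Covering properties, smooth norms
and Kadec norms inside separable Rosenthal compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents


\section{Introduction}

A Rosenthal compact space is a compact space homeomorphic to a set of Baire-1
functions on a Polish space, with the pointwise topology. The basic example is
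the bidual ball of a separable Banach space not containing $\ell_1$ \cite{OR}.
S. Todor\v{c}evi\'{c} \cite{To} showed that the class also contains
compactifications of some of the trees which R. Haydon \cite{Ha} used to produce
counterexamples in renorming theory (see also \cite{KM}). These examples are not
separable. We consider the problem of whether such behavior can occur
\emph{inside} a separable Rosenthal compact space, and we show that it cannot.

The work has two parts. The first proves a covering theorem and uses it to decide
when the dual of a separable Banach space has a G\^{a}teaux smooth norm. The second
concerns Kadec norms and Borel sets for the pointwise topology. Both deal with the
following class, whose members need not be separable.

\begin{defn}
By $\sss$ we denote the class of continuous images of closed subspaces of separable
Rosenthal compacta.
\end{defn}

A family of sets is \emph{isolated} if its members are pairwise disjoint and
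relatively open in its union. A space is \emph{weakly $\theta$-refinable} if every
open cover has a $\sg$-isolated refinement. A compact space is \emph{descriptive} if
it has a $\sg$-isolated network. It is \emph{fragmentable} if, for some metric on it,
every non-empty subset has non-empty relatively open subsets of arbitrarily small
diameter.

\begin{thm}
\label{A} Let $M\in\sss$ and let $(U_\xi)_{\xi<\kappa}$ be a transfinite sequence of
open subsets of $M$ with union $Y$. For $k\in Y$ put
$\alpha(k)=\min\{\xi:k\in U_\xi\}$. Then $Y$ is a countable union of sets on each of
which the restriction of $\alpha$ is locally constant. Consequently, $M$ is
hereditarily weakly $\theta$-refinable, and $M$ is descriptive if and only if it is
fragmentable.
\end{thm}

The closest earlier result known to us is due to W. Marciszewski \cite{Ma}, who
obtained a hereditary covering property for compacta of Baire-1 functions with
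countable supports. Theorem \ref{A} has the following consequence.

\begin{thm}
\label{B} Let $E$ be one of the following spaces.
\begin{enumerate}
\item[(a)] The dual of a separable Banach space.
\item[(b)] A closed subspace of a quotient of $X^*$, where $X$ is separable and does
not contain $\ell_1$.
\item[(c)] The space $C(M)$, where $M\in\sss$.
\end{enumerate}
Then the following are equivalent.
\begin{enumerate}
\item[(1)] $E$ has an equivalent norm whose dual norm is weak* locally uniformly
rotund (and so, strictly convex).
\item[(2)] $E$ has an equivalent G\^{a}teaux smooth norm.
\item[(3)] $E$ has a Lipschitz, G\^{a}teaux differentiable bump function.
\item[(4)] $(B_{E^*},w^*)$ is fragmentable.
\end{enumerate}
\end{thm}

The implications $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ are known for all
Banach spaces. The converses are the point, and in general they fail. M. Talagrand
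showed that $C[0,\omega_1]$ satisfies (2) but has no strictly convex dual norm (see
\cite[VII.5]{DGZ}). Haydon \cite{Ha} constructed Asplund spaces, which satisfy (4),
for which (2) fails. We know of no earlier proof of the converses for duals of
separable spaces.

We turn to the second part. Write $\tau_p$ for the pointwise topology and LUR for
``locally uniformly rotund''. A norm is $\tau_p$-Kadec if $\tau_p$ and the norm
topology agree on its unit sphere.

\begin{thm}
\label{C} For every $M\in\sss$, the space $C(M)$ has an equivalent $\tau_p$-Kadec
norm. The norm can be taken $\tau_p$-lower semicontinuous and LUR.
\end{thm}

Haydon, A. Molt\'{o} and J. Orihuela \cite{HMO} proved this for separable compacta of
functions with countably many discontinuities. They conjectured that $C(K)$ has some
equivalent LUR norm for every separable Rosenthal compact $K$. That statement is
contained in Theorem \ref{C}, but our subject is two features which it leaves out.
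One is the pointwise topology. The other is the passage to closed subspaces, which is
not formal: every compact space embeds into a cube, and cubes satisfy the conclusion
of Theorem \ref{C} (see \cite[VII]{DGZ}). The two features give, respectively, the two
corollaries below.

\begin{cor}
\label{D} Let $M\in\sss$.
\begin{enumerate}
\item[(a)] The norm, weak and pointwise topologies of $C(M)$ have the same Borel sets.
\item[(b)] For every topological space $T$, every separately continuous real function
on $T\times M$ is Borel. If $T$ is Baire, the function is jointly continuous at each
point of $G\times M$, for some dense $G_\delta$ subset $G$ of $T$.
\end{enumerate}
\end{cor}

Problems on these Borel structures are discussed in \cite{MPo}. For $\beta\nn$ all
three are different \cite{MPl}.

\begin{cor}
\label{E} For a separable Banach space $X$ the following are equivalent: $X$ does not
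contain $\ell_1$; every quotient of $X^*$ has an equivalent LUR norm; every quotient
of $X^*$ has an equivalent Kadec norm.
\end{cor}

Theorem \ref{C} also shows that the compacta of \cite{To} and \cite{KM} without Kadec
renorming do not embed into any separable Rosenthal compact space.

Let us comment on the proofs. The method shares the idea of Ramsey canonicalization with the classification of separable
Rosenthal compacta by S. A. Argyros, P. Dodos and V. Kanellopoulos \cite{ADK}, and it
has two steps. First, an uncountable obstruction is converted into a family indexed
by a tree, with codes in $\nn^\nn$ keeping the limits along branches inside an
analytic set. Second, Ramsey theory is used to make a tree of functions canonical,
so that only finitely many kinds of behavior survive.

The first step suffices for Theorem \ref{A}. The space $M$ need not be definable in
any sense. We get around this by replacing each point of $M$ that we use with a point
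of a countable dense subset of the ambient space. Theorem \ref{C} needs both steps.
A pointwise approximation can be used at boundedly many points at a time, whereas the
trees of functions to be approximated are infinite. Theorem \ref{canon} reduces such a
tree, with no loss of ordinal rank, to finitely many values. The tree can then be
copied, and this raises its rank.

Several other ideas are borrowed. The gluing of finite configurations is modeled on
proofs of the $G_0$-dichotomy \cite{KST,Mil}. Cushioned families, and the descent of
ordinals that goes with them, originate with E. Michael \cite{Mi}; finite versions
appear in the work of H. Junnila \cite{Ju}. The rank is a variant of Bourgain's index
\cite{Bo}. Fact \ref{ramsey} is the alternation argument of NIP theories. One level of
Theorem \ref{canon} is close to the splitting of independent pairs in \cite{KL}, and
Lemma \ref{shatter} is a weak form of known estimates \cite{MV}. Isolation by
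boundedly many points has an analogue for finite VC dimension in \cite{BKS}.

The preliminaries and the first step of the method are in \S 2. Theorems \ref{A} and
\ref{B} are proved in \S 3. The Ramsey theorem occupies \S 4, and the copying
argument \S 5. Theorem \ref{C} and its corollaries are proved in \S 6.


\section{Preliminaries}

\subsection{Quoted results}

Scalars are real and $\nn=\{0,1,\dots\}$. A norm is LUR if $\|x_n\|=\|x\|=1$ and
$\|x_n+x\|\to2$ imply $x_n\to x$. A dual norm is weak*-LUR if these hypotheses imply
weak* convergence. We use the following known results.

\begin{enumerate}
\item[(R1)] Rosenthal compacta are sequentially compact \cite{BFT}. If $K$ is a
Rosenthal compact space with a countable dense subset $D$, then
$\{x|_D:x\in C(K)\}$ is analytic in $\rr^D$ \cite{Go}.
\item[(R2)] A fragmentable compact space is sequentially compact, and it is fragmented
by a metric whose topology is finer than the given one \cite{Ri1,Fa}. Descriptive
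compacta are fragmentable (see \cite{OnR}).
\item[(R3)] If $E$ has a Lipschitz, G\^{a}teaux differentiable bump function, then
$(B_{E^*},w^*)$ is fragmentable. This is due to N. Ribarska \cite{Ri2} for smooth
norms and to M. Fosgerau in general; see \cite[Chapter 5]{Fa}.
\item[(R4)] If $(B_{E^*},w^*)$ is descriptive, or if $E=C(M)$ with $M$ descriptive,
then $E$ has an equivalent norm whose dual norm is weak*-LUR \cite{Ra2}.
\item[(R5)] Let $F$ be a norming linear subspace of $E^*$. Suppose that for every
$\ee>0$ the space $E$ is a countable union of sets $A$ with the following property:
each $x\in A$ lies in a $\sg(E,F)$-open half-space $H$ with
$\mathrm{diam}(A\cap H)<\ee$. Then $E$ has an equivalent $\sg(E,F)$-lower
semicontinuous LUR norm \cite{MOT,Ra1}.
\end{enumerate}

\subsection{Schemes}

Fix $M\in\sss$. Choose a separable Rosenthal compact space $K$, a closed set
$L\subseteq K$, a continuous surjection $\varrho:L\to M$ and a countable dense subset
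$D$ of $K$. By (R1) there is a surjection $\pi:\nn^\nn\to B_{C(K)}$ such that
$c\mapsto\pi(c)(d)$ is continuous for every $d\in D$. Put $B=B_{C(M)}$. For each
$x\in B$ fix an extension $\tilde x\in B_{C(K)}$ of $x\circ\varrho$, and a code
$c(x)\in\nn^\nn$ with $\pi(c(x))=\tilde x$.

Given positive integers $(l_n)_n$, we write
\[ T_n=\prod_{j<n}\{0,\dots,l_j\},\qquad \Omega=\prod_{j\in\nn}\{0,\dots,l_j\}. \]
For $\psi:T_{n+1}\to B$ and $i\leq l_n$, define $\psi_i:T_n\to B$ by
$\psi_i(t)=\psi(t\con i)$. We write $\tilde\psi(t)$ for the extension of $\psi(t)$.

\begin{defn}
A scheme is a sequence $(\Psi_n)_n$, where $\Psi_n$ is a non-empty set of maps
$T_n\to B$, such that the following hold.
\begin{enumerate}
\item[(S1)] If $\psi\in\Psi_{n+1}$, then $\psi_i\in\Psi_n$ for every $i\leq l_n$.
\item[(S2)] For $t\in T_n$, the sequence $c(\psi(t))|n$ does not depend on
$\psi\in\Psi_n$.
\end{enumerate}
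\end{defn}

\begin{lem}
\label{scheme} For every scheme there are continuous functions
$f_d:\Omega\to[-1,1]$ $(d\in D)$ with the following properties.
\begin{enumerate}
\item[(1)] Every sequence in $\{f_d:d\in D\}$ has a pointwise convergent subsequence.
\item[(2)] Let $n\in\nn$, $d\in D$ and let $F\subseteq\rr^{T_n}$ be closed. If
$(\tilde\psi(t)(d))_{t\in T_n}\in F$ for all $\psi\in\Psi_n$, then
$(f_d(t\con w))_{t\in T_n}\in F$ for all $w\in\prod_{j\geq n}\{0,\dots,l_j\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a_t$ be the sequence in (S2). By (S1), $a_{t\con i}$ extends $a_t$. Hence
$\zeta(z)=\bigcup_n a_{z|n}$ defines a continuous map $\Omega\to\nn^\nn$. Put
$f_d(z)=\pi(\zeta(z))(d)$. Each $\pi(\zeta(z))$ is continuous on $K$, so (1) follows
from the sequential compactness of $K$.

For (2), choose $\psi^m\in\Psi_{n+m}$ for every $m$, and let $w|m$ denote the first
$m$ terms of $w$. By (S1), the map $t\mapsto\psi^m(t\con w|m)$ belongs to $\Psi_n$.
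By (S2), the code of $\psi^m(t\con w|m)$ tends to $\zeta(t\con w)$. Now let
$m\to\infty$.
\end{proof}


\section{The covering theorem and smooth norms}

\subsection{Cushioned sets}

Let $Y\subseteq M$ and $\xxx\subseteq B$. Call $A\subseteq Y$ \emph{cushioned} if one
can assign to each $k\in A$ a non-empty finite set $\Phi(k)\subseteq\xxx$ so that the
following hold.
\begin{enumerate}
\item[(C1)] $x(k)>1/2$ for all $k\in A$ and $x\in\Phi(k)$.
\item[(C2)] Each $p\in A$ has a neighborhood $W$ such that for every $k\in W\cap A$
there is $x\in\Phi(k)$ with $x(p)\neq0$.
\end{enumerate}
Subsets of cushioned sets are cushioned.

\begin{prop}
\label{cushion} Suppose that for every $k\in Y$ there is $x\in\xxx$ with $x(k)>1/2$.
Then $Y$ is a countable union of cushioned sets.
\end{prop}

\begin{proof}
Call a set small if it is a countable union of cushioned sets, and assume that $Y$ is
not small. Take $l_n=1$ for all $n$. We construct a scheme of maps with values in
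$\xxx$, and points $d_n\in D$, such that the following hold.
\begin{enumerate}
\item[(i)] The set $A_n$ of those $k\in Y$ for which some $\psi\in\Psi_n$ satisfies
$\psi(t)(k)>1/2$ for all $t\in T_n$ is not small.
\item[(ii)] If $\psi\in\Psi_{n+1}$ and $t\in T_n$, then $\tilde\psi_0(t)(d_n)>1/2$ and
$\tilde\psi_1(t)(d_n)<1/4$.
\end{enumerate}
Let $\Psi_0$ consist of all maps $T_0\to\xxx$, so that $A_0=Y$. Given $\Psi_n$, choose
a witness $\psi^k\in\Psi_n$ for each $k\in A_n$. Let $A'$ be the set of $k\in A_n$ for
which there is $p\in A_n$ with
\[ \psi^p(t)(k)>1/2\quad\text{and}\quad\psi^k(t)(p)=0\qquad\text{for all }t\in T_n. \]
The set $A_n\setminus A'$ is cushioned. Indeed, take $\Phi(k)$ to be the range of
$\psi^k$, and for a given $p$ take $W=\bigcap_t\{\psi^p(t)>1/2\}$. So $A'$ is not
small.

For $k\in A'$ choose such a point $p$, and define $\psi:T_{n+1}\to\xxx$ by
$\psi_0=\psi^p$ and $\psi_1=\psi^k$. All values of $\psi$ exceed $1/2$ at $k$. The
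inequalities in (ii) hold at every point of $\varrho^{-1}(p)$, hence at some $d\in D$.
There are only countably many possibilities for $d$ and for the sequences
$c(\psi(t))|(n+1)$, $t\in T_{n+1}$. One possibility occurs for a set of points $k$
that is not small. It determines $d_n$, and the corresponding maps $\psi$ form
$\Psi_{n+1}$. This completes the construction.

By Lemma \ref{scheme}(2), $f_{d_n}(z)\geq1/2$ if $z(n)=0$, and $f_{d_n}(z)\leq1/4$ if
$z(n)=1$. Thus $(f_{d_n})_n$ has no pointwise convergent subsequence, contrary to
Lemma \ref{scheme}(1).
\end{proof}

\subsection{Proof of Theorem \ref{A}}

Call a pair $(A,b)$ \emph{admissible} if $A\subseteq Y$, $b$ is an ordinal-valued
function on $A$, and each $p\in A$ has a neighborhood $W$ with $b\geq\alpha(p)$ on
$W\cap A$. The set $Y$ with the constant function $\kappa$ is admissible.
\medskip

\noindent\textsc{Claim.} \textit{Let $(A,b)$ be admissible. Then
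$A=A^0\cup\bigcup_{j\in\nn}A_j$, where $\alpha|_{A^0}$ is locally constant and each
$A_j$ carries a function $b_j$ such that $(A_j,b_j)$ is admissible and $b_j<b$ on
$A_j$.}
\medskip

\noindent\textit{Proof of the claim.} Let $A^1$ be the set of $q\in A$ which have an
open neighborhood $W_q$ with $b>\alpha(q)$ on $W_q\cap A$. Put $A^0=A\setminus A^1$.

Let $p\in A^0$. Take an open set $W$ with $p\in W\subseteq U_{\alpha(p)}$ and
$b\geq\alpha(p)$ on $W\cap A$. If $p'\in W\cap A^0$, then $\alpha(p')\leq\alpha(p)$.
Since $p'\notin A^1$, there is $k\in W\cap A$ with $b(k)\leq\alpha(p')$, and so
$\alpha(p)\leq\alpha(p')$. Hence $\alpha$ is constant on $W\cap A^0$.

For $q\in A^1$ choose $x_q\in B$ with $x_q(q)=1$ which vanishes outside
$W_q\cap U_{\alpha(q)}$. Let $\xxx=\{x_q:q\in A^1\}$. For $x\in\xxx$ pick $q$ with
$x=x_q$ and put $a(x)=\alpha(q)$. Then
\begin{equation}
\label{between} \alpha(k)\leq a(x)<b(k)\qquad\text{whenever }k\in A\text{ and }x(k)\neq0.
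\end{equation}
By Proposition \ref{cushion}, $A^1$ is a union of cushioned sets $A_j$, with
assignments $\Phi_j$. Put $b_j(k)=\max\{a(x):x\in\Phi_j(k)\}$. By (C1) and
(\ref{between}), $b_j<b$. By (C2) and (\ref{between}), $(A_j,b_j)$ is admissible.
\hfill$\lozenge$
\medskip

Iterating the claim from $(Y,\kappa)$, we obtain admissible pairs $(A_s,b_s)$ for
$s\in\nn^{<\nn}$. A point of $Y$ outside all the sets $A_s^0$ would produce an
infinite strictly decreasing sequence of ordinals. So the sets $A_s^0$ cover $Y$,
which is the first assertion.

The level sets of $\alpha$ in each $A_s^0$ form an isolated family refining
$(U_\xi)_\xi$. A relatively open cover of a subspace can be extended to a family of
open subsets of $M$ and well-ordered. Hence every subspace is weakly
$\theta$-refinable.

Finally, let $M$ be fragmentable and take a metric as in (R2). For each $n\geq1$,
transfinite recursion gives an open cover $(U_\xi)_\xi$ for which the level sets of
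$\alpha$ have diameter less than $1/n$. Thus $M$ has a $\sg$-isolated cover by sets of
diameter less than $1/n$. The metric topology is finer than the given one, so these
covers together form a network. The converse is part of (R2). \qed

\subsection{Proof of Theorem \ref{B}}

A norm with strictly convex dual is G\^{a}teaux smooth, and a smooth norm yields a
Lipschitz smooth bump. Together with (R3), this leaves only $(4)\Rightarrow(1)$.
Assume (4).

In case (b), the ball $B_{X^{**}}$ is a separable Rosenthal compact space, by \cite{OR}
and Goldstine's theorem. If $E\subseteq X^*/N$, then $B_{E^*}$ is a continuous image
of $B_{X^{**}}\cap N^\perp$. So $B_{E^*}\in\sss$. It is descriptive by Theorem \ref{A},
and (R4) applies.

In case (a), write $E=X^*$. By (R2), $B_{X^{**}}$ is sequentially compact. Therefore
every bounded sequence in $X$ has a weakly Cauchy subsequence, $X$ does not contain
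$\ell_1$, and we are in case (b).

In case (c), $M$ embeds into $B_{E^*}$ and so is fragmentable. Apply Theorem \ref{A}
and (R4). \qed


\section{Canonicalizing trees of independent blocks}

This section is purely combinatorial. Its main result is Theorem \ref{canon}.

\subsection{Homogeneous sets}

Let $C$ be finite and $A\subseteq C^N$. A set $H\subseteq\{1,\dots,N\}$ is
\emph{$p$-homogeneous} for $A$ if the trace $A|s=\{x\circ s:x\in A\}$ is the same for
all strictly increasing maps $s:\{1,\dots,p\}\to H$.

\begin{fact}
\label{ramsey} $\mathrm{(1)}$ Given $C$, $p$, $m$ and $a$, there is $N$ such that any
$a$ subsets of $C^N$ have a common $p$-homogeneous set of size $m$.\\
$\mathrm{(2)}$ Let $H$ be $p$-homogeneous for $A$ and let $x\in A$. Suppose that
$j_1<j_1'<\dots<j_p<j_p'$ are in $H$ and $\{x(j_q),x(j'_q)\}=\{c,c'\}$ for all $q$.
Then $\{c,c'\}^p\subseteq A|s$ for every strictly increasing $s:\{1,\dots,p\}\to H$.
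\end{fact}

Part (1) is Ramsey's theorem. For (2), any pattern in $\{c,c'\}^p$ is read off $x$ by
choosing one index from each pair, and homogeneity moves it to $s$.

\begin{lem}
\label{shatter} For every $p$ and $c>0$ there is $N$ with the following property. Let
$h_1,\dots,h_N$ be $[-1,1]$-valued functions on a finite probability space with
$\mathbb{E}|h_j-h_{j'}|\geq c$ for $j\neq j'$. Then there are $j_1<\dots<j_p$ and
points $\sg_\tau$ $(\tau\in2^p)$ such that
$h_{j_{q'}}(\sg_\tau)-h_{j_q}(\sg_\tau)\geq c/4$ whenever $\tau(q)=0$ and
$\tau(q')=1$.
\end{lem}

\begin{proof}
Let $C$ be a finite partition of $[-1,1]$ into intervals of length at most $c/8$. Let
$A\subseteq C^N$ be the set of patterns of $(h_j)_j$ at the points of the space. Take
$m$ with $mc/4\geq p|C|^2$. For $N$ large there is a $p$-homogeneous set of size $2m$,
which we split into $m$ consecutive pairs $j<j'$.

At some point, the average of $|h_j-h_{j'}|$ over these pairs is at least $c$. At that
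point at least $mc/4$ pairs satisfy $|h_j-h_{j'}|\geq c/2$. Of these, $p$ determine the
same two intervals, which are at distance at least $c/4$. Apply Fact \ref{ramsey}(2).
\end{proof}

\subsection{Large families of cells}

Fix non-empty sets $Z$ and $I$. A \emph{label} is a family $R=(R(f,f'))_{f,f'\in I}$ of
subsets of $Z$. For $\ff=(f_1,\dots,f_p)\in I^p$ and $\sg\in2^p$ we put
\[ R[\ff,\sg]=\bigcap\{R(f_q,f_{q'}):\sg(q)=0,\ \sg(q')=1\}, \]
which is $Z$ if $\sg$ is constant. A \emph{cell} of length $r$ is a tuple
$(E;R_1,\dots,R_r)$, where $E\subseteq Z$ and the $R_b$ are labels. A \emph{shape} is a
finite sequence $\gamma=(\gamma_1,\dots,\gamma_r)$ of countable ordinals. Its
\emph{weight} is the ordinal $\omega^{\gamma_1}+\dots+\omega^{\gamma_r}$. The next
definition is by recursion on the weight.

\begin{defn}
\label{large} A finite indexed family $\ccc$ of cells of length $r$ is $\gamma$-large
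in the following cases.
\begin{enumerate}
\item[(i)] $r=0$, and all cells are non-empty.
\item[(ii)] $\gamma_r=0$, and for every $p\geq1$ there is $\ff\in I^p$ such that the
cells
\[ (E\cap R_r[\ff,\sg];R_1,\dots,R_{r-1}),\qquad
(E;R_1,\dots,R_r)\in\ccc,\ \sg\in2^p, \]
form a $(\gamma_1,\dots,\gamma_{r-1})$-large family.
\item[(iii)] $\gamma_r>0$, and for all $\beta<\gamma_r$ and $k\geq1$ the
$(\beta,k)$-expansion of $\ccc$ is large. This expansion is obtained by replacing
$\gamma_r$ with $k$ copies of $\beta$, and the last label of each cell with $k$ copies
of itself.
\end{enumerate}
\end{defn}

\begin{lem}
\label{basic} Let $\ccc$ be $\gamma$-large.
\begin{enumerate}
\item[(1)] (Transfer) Let $\ccc'$ be a finite family of cells of length $r$. Suppose
that for each $(E';R'_1,\dots,R'_r)\in\ccc'$ there are $(E;R_1,\dots,R_r)\in\ccc$ and
$\rho:E\to E'$ with $\rho(E\cap R_b(f,f'))\subseteq R'_b(f,f')$ for all $b,f,f'$. Then
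$\ccc'$ is $\gamma$-large.
\item[(2)] (Deletion) Largeness is preserved if the $b$-th entry is deleted from
$\gamma$ and the $b$-th label from every cell.
\item[(3)] For every cell of $\ccc$ we have $E\neq\varnothing$, and for every $b\leq r$
there are $f,f'$ with $E\cap R_b(f,f')\neq\varnothing$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows by induction on the weight, since $\rho$ maps $E\cap R_r[\ff,\sg]$
into $E'\cap R'_r[\ff,\sg]$.

For (2) with $b=r$, use (iii) with $(\beta,k)=(0,1)$ if $\gamma_r>0$, and then use (ii)
with $p=1$. For $b<r$, apply the inductive hypothesis to the families appearing in (ii)
or (iii).

For (3), deleting all labels gives $E\neq\varnothing$. Next, delete all labels but the
$b$-th, lower its ordinal to $0$ by (iii), and use (ii) with $p=2$.
\end{proof}

Two consequences will be used freely. If a witness for (ii) exists for some $p$, then
one exists for every smaller $p$. If the $(\beta,k)$-expansion of a family is large,
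then so is the $(\beta',k')$-expansion for every lexicographically smaller pair
$(\beta',k')$.

\subsection{Canonicalization}

Let $C$ be a finite set and $\chi:I\times Z\to C$. For a label $R$ and $c,c'\in C$
define the label
\[ R^{c,c'}(f,f')=\{z\in R(f,f'):\chi(f,z)=c,\ \chi(f',z)=c'\}. \]

\begin{thm}
\label{canon} Let $\ccc$ be $\gamma$-large and let $\ppp$ be a finite partition of $Z$.
Then each cell $(E;R_1,\dots,R_r)$ can be replaced by a cell
\[ (E\cap P;R_1^{c_1,c'_1},\dots,R_r^{c_r,c'_r}), \]
where $P\in\ppp$ and the colors depend on the cell, so that the family remains
$\gamma$-large.
\end{thm}

\begin{proof}
We use induction on the weight, for all $\ccc$ and $\ppp$ simultaneously. The case
$r=0$ is clear. Write $\ccc=((E_j;R_{j,1},\dots,R_{j,r}))_{j\in J}$. Note that there are
only finitely many possible replacements for $\ccc$.
\medskip

\noindent\textbf{Case 1.} $\gamma_r>0$. Fix $\beta<\gamma_r$ and $k$, and put
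$k'=k|C|^{2|J|}$. Apply the inductive hypothesis to the $(\beta,k')$-expansion. Each of
the last $k'$ positions receives an element of $(C^2)^J$, so $k$ of them receive the
same element. Delete the other $k'-k$ positions. This gives a replacement for $\ccc$
whose $(\beta,k)$-expansion is large. One replacement works for a lexicographically
cofinal set of pairs $(\beta,k)$, hence for all of them.
\medskip

\noindent\textbf{Case 2.} $\gamma_r=0$. It is enough to find, for each $p$, a
replacement satisfying (ii) for this $p$, because one replacement will then work for
infinitely many $p$. Put $\Lambda=\ppp\times(C^2)^{r-1}$. Let $N$ be given by Fact
\ref{ramsey}(1) for the set $2\times C$, with $m=2p|C|^2$ and $a=|J||\Lambda|$.

Take $\ff\in I^N$ witnessing (ii) for $\ccc$. Apply the inductive hypothesis to the
resulting family, with the partition generated by $\ppp$ and the functions
$\chi(f_q,\cdot)$, $q\leq N$. For $j\in J$ and $\sg\in2^N$ we obtain a set
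\[ E_{j,\sg}\subseteq E_j\cap R_{j,r}[\ff,\sg] \]
on which $\chi(f_q,\cdot)$ has a constant value $e_{j,\sg}(q)$. We also obtain
$\lambda(j,\sg)\in\Lambda$, which records the member of $\ppp$ containing $E_{j,\sg}$
and the colors of the first $r-1$ labels. With these colored labels, the sets
$E_{j,\sg}$ form a $(\gamma_1,\dots,\gamma_{r-1})$-large family.

Let $H$, of size $m$, be $p$-homogeneous for all the sets
\[ A_{j,\lambda}=\big\{(\sg(q),e_{j,\sg}(q))_{q\leq N}:\lambda(j,\sg)=\lambda\big\}, \]
and let $s$ enumerate its first $p$ elements. Choose $\sg^*\in2^N$ which takes the
values $0,1,0,1,\dots$ along $H$, and put $\lambda_j=\lambda(j,\sg^*)$. For each $j$,
among the $p|C|^2$ consecutive pairs of $H$ there are $p$ on which $e_{j,\sg^*}$ takes
the same pair of values $(c_j,c'_j)$.

By Fact \ref{ramsey}(2), for every $j$ and $\tau\in2^p$ there is $\sg$ with
$\lambda(j,\sg)=\lambda_j$ and $\sg\circ s=\tau$, such that $e_{j,\sg}(s(q))$ equals
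$c_j$ if $\tau(q)=0$ and $c_j'$ if $\tau(q)=1$. If $P_j$ is the first coordinate of
$\lambda_j$, then
\[ E_{j,\sg}\subseteq E_j\cap P_j\cap R_{j,r}^{c_j,c'_j}[\ff\circ s,\tau]. \]
By transfer, $\ff\circ s$ witnesses (ii) for the replacement given by
$(\lambda_j,c_j,c_j')_{j\in J}$.
\end{proof}


\section{Functions on a product of finite sets}

Let $\Omega=\prod_n\{0,\dots,l_n\}$ and
$\Omega_n=\{z\in\Omega:z(j)=0\text{ for }j<n\}$. We denote by $ie_n$ the point with
value $i$ at $n$ and $0$ elsewhere. Points with disjoint supports are added
coordinatewise. The whole section is the proof of the following result.

\begin{thm}
\label{product} Let $\ee>0$ and let $(\delta_n)_n$ be positive numbers tending to $0$.
Let $u_{n,i}:\Omega\to[-1,1]$ $(n\in\nn$, $1\leq i\leq l_n)$ be continuous, and put
$I_n=\{u_{m,i}:m\geq n,\ 1\leq i\leq l_m\}$. Assume the following.
\begin{enumerate}
\item[(H1)] $u_{n,i}(z+ie_n)-u_{n,i}(z)\geq\ee$ for all $z\in\Omega_{n+1}$.
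\item[(H2)] For any list of at most $n$ pairs $(f,z)\in I_n\times\Omega_{n+1}$ there is
a probability vector $(\lambda_i)_{i=1}^{l_n}$ such that, for each pair in the list,
\[ \Big|\sum_i\lambda_if(z+ie_n)-f(z)\Big|\leq\delta_n. \]
\end{enumerate}
Then some sequence in $I_0$ has no pointwise convergent subsequence.
\end{thm}

Assume, toward a contradiction, that every sequence in $I_0$ has a pointwise convergent
subsequence. Put $\theta=\ee/80$. We apply \S 4 with $Z=\Omega$ and $I=I_0$. For
$g\in\rr$ define the label
\[ R_n^g(f,f')=\begin{cases}\{z:f'(z)-f(z)\geq g\}&\text{if }f,f'\in I_n,\\
\varnothing&\text{otherwise.}\end{cases} \]

A \emph{profile} is a pair $(\gamma,g)$, where $\gamma$ is a shape of length $r$ and
$g\in\rr^r$. It is \emph{realized at stage $n$} if the single cell
$(\Omega_n;R_n^{g_1},\dots,R_n^{g_r})$ is $\gamma$-large. By transfer, this is preserved
when $n$ or any $g_b$ is lowered. The profile is \emph{persistent} if $(\gamma,g-\eta)$
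is realized at stage $n$ for all $n$ and all $\eta>0$. Here $\eta$ is subtracted from
every coordinate.

\subsection{A maximal profile}

\begin{lem}
\label{bound} There is $\beta<\omega_1$ such that $((\beta),(\theta/2))$ is not realized
at stage $0$.
\end{lem}

\begin{proof}
Put $R=R_0^{\theta/2}$. Call a finite family of closed sets unbounded if, with the label
$R$, it is $(\beta)$-large for every $\beta<\omega_1$. Such a family is
$(\beta+1)$-large, hence $(\beta,\beta)$-large, hence $(\beta,0)$-large. So for each
$\beta$ there is $\ff\in I^2$ such that its refinement by the sets $R[\ff,\sg]$ is
$(\beta)$-large. As $I^2$ is countable, one pair $\ff$ works for all $\beta$, and the
refinement is again unbounded.

If $\{\Omega\}$ were unbounded, iteration would give pairs $(f_j,f_j')$ such that, for
every choice of signs, the closed sets $\{\pm(f_j'-f_j)\geq\theta/2\}$ have the finite
intersection property. By compactness, $(f'_j-f_j)_j$ would have no pointwise convergent
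subsequence. This contradicts our assumption.
\end{proof}

\begin{lem}
\label{max} There is a persistent profile $(\gamma,g)$, of some length $r\geq0$, with
$g\in[\theta,2]^r$ and the following properties.
\begin{enumerate}
\item[(M1)] If $(\gamma,h)$ is persistent, $b\leq r$, and $h_a\geq g_a$ for all $a<b$,
then $h_b\leq g_b$.
\item[(M2)] $(\gamma\con0,g\con\theta)$ is not persistent.
\end{enumerate}
\end{lem}

\begin{proof}
Start with the empty profile. Suppose that a persistent $(\gamma,g)$ of length $b-1$ has
been constructed and that (M2) fails for it. Consider the set of $\beta<\omega_1$ for
which $(\gamma\con\beta,g\con\theta)$ is persistent. It is an initial segment containing
$0$. It is bounded, by deletion and Lemma \ref{bound}, and it is closed under limits, by
Definition \ref{large}(iii). Let $\gamma_b$ be its maximum.

The set of $t\geq\theta$ for which $(\gamma\con\gamma_b,g\con t)$ is persistent is
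closed, and it is bounded by $2$ by Lemma \ref{basic}(3). Let $g_b$ be its maximum, and
append $(\gamma_b,g_b)$ to the profile.

If $\gamma_{b+1}$ is defined, delete the $b$-th entry and lower $g_{b+1}$ to $\theta$.
The maximality of $\gamma_b$ then gives $\gamma_{b+1}\leq\gamma_b$. If the process never
stopped, we would have $\gamma_b=\beta$ for all $b\geq b_0$, for some $\beta$ and $b_0$.
The first $b_0-1$ entries followed by any number of entries $(\beta,\theta)$ would be
persistent. So would the first $b_0-1$ entries followed by $(\beta+1,\theta)$, contrary
to the choice of $\gamma_{b_0}$.

Hence the process stops, which is (M2). Property (M1) follows from deletion and the
choice of $g_b$.
\end{proof}

Fix this profile. For $m\geq1$ let $F_m$ be the set of $h\in[-2,2]^r$ such that
$(\gamma,h-1/m)$ is realized at stage $m$.

\begin{lem}
\label{conc} For every $\eta>0$ there is $m$ with the following property. If $G$ is a
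random vector taking finitely many values, all in $F_m$, and $\mathbb{E}G_b\geq g_b-1/m$
for all $b$, then
\[ \mathbb{P}(G_b\geq g_b-\eta\text{ for all }b)\geq1-\eta. \]
\end{lem}

\begin{proof}
Otherwise take a counterexample for each $m$, and let $\mu$ be a weak* limit of a
subsequence of their laws. The sets $F_m$ decrease, so $\mu$ is carried by
$\bigcap_m\overline{F}_m$. If $h$ lies in this intersection, it is within $1/(2m)$ of
$F_{2m}$ for every $m$, and therefore $(\gamma,h)$ is persistent.

Moreover, $\int h_b\,d\mu\geq g_b$ for all $b$. By (M1) and induction on $b$, we get
$h_b=g_b$ almost everywhere. So $\mu$ is the point mass at $g$. Along the subsequence,
the open set $\{h:h_b>g_b-\eta\text{ for all }b\}$ then has mass tending to $1$, a
contradiction.
\end{proof}

\subsection{Copying the profile}

Fix $n_*\in\nn$, $\eta>0$ and $p\geq1$. We shall find $\ff\in I^p$ such that the cells
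\begin{equation}
\label{goal}
\big(\Omega_{n_*}\cap R^\theta_{n_*}[\ff,\tau];\,
R_{n_*}^{g_1-\eta},\dots,R_{n_*}^{g_r-\eta}\big),\qquad\tau\in2^p,
\end{equation}
form a $\gamma$-large family. This shows that $(\gamma\con0,g\con\theta)$ is persistent,
which contradicts (M2) and proves Theorem \ref{product}.
\medskip

\noindent\textbf{Step 1. Parameters.} Let $N$ be given by Lemma \ref{shatter} for $p$ and
$c=\ee/10$. Choose $q$ with $\ee q/8\geq N$. Put $\eta'=\min\{\eta/2,\ee2^{-q-3}\}$, let
$m$ be given by Lemma \ref{conc} for $\eta'$, and put $\delta=\min\{1/m,\eta,\ee\}/8$.
Choose
\[ n_1\geq\max\{n_*,\,m,\,(2r+q)2^q\} \]
such that $q\delta_n\leq\delta$ for all $n\geq n_1$. By uniform continuity, choose
$n_1<n_2<\dots<n_{q+1}=n'$ such that for $j\leq q$ and all $i$,
\begin{equation}
\label{osc} |u_{n_j,i}(z)-u_{n_j,i}(z')|\leq\ee/160\qquad\text{whenever }
z|n_{j+1}=z'|n_{j+1}.
\end{equation}
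Let $\Sigma$ be the finite set of points of $\Omega$ supported by $\{n_1,\dots,n_q\}$.
\medskip

\noindent\textbf{Step 2. Canonicalization.} Partition $[-1,1]^\Sigma$ into finitely many
cubes of side at most $\delta$. For $z\in\Omega_{n'}$ let $\chi(f,z)$ be the cube
containing $(f(t+z))_{t\in\Sigma}$. Define $\chi$ arbitrarily for other $z$.

The profile $(\gamma,g-\delta)$ is realized at stage $n'$. By Theorem \ref{canon}, there
are labels $Q_b=(R_{n'}^{g_b-\delta})^{c_b,c'_b}$ such that
$(\Omega_{n'};Q_1,\dots,Q_r)$ is $\gamma$-large. By Lemma \ref{basic}(3), we can choose
$f_b,f'_b\in I_{n'}$ and $w_b\in\Omega_{n'}\cap Q_b(f_b,f'_b)$. Put
\[ G_b(t)=f'_b(t+w_b)-f_b(t+w_b)\qquad(t\in\Sigma). \]
Then $G_b(0)\geq g_b-\delta$. If $z\in\Omega_{n'}\cap Q_b(f,f')$, then $f,f'\in I_{n'}$,
and equality of colors gives $f'(t+z)-f(t+z)\geq G_b(t)-2\delta$ for all $t\in\Sigma$.
By transfer along the maps $z\mapsto t+z$, the cells
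\begin{equation}
\label{copies}
\big(t+\Omega_{n'};\,R_{n_1}^{G_1(t)-2\delta},\dots,R_{n_1}^{G_r(t)-2\delta}\big),
\qquad t\in\Sigma,
\end{equation}
form a $\gamma$-large family. In particular, $G(t)\in F_m$ for every $t\in\Sigma$.
\medskip

\noindent\textbf{Step 3. A random cube.} We choose $i_q,i_{q-1},\dots,i_1$ at random, in
this order, with $1\leq i_j\leq l_{n_j}$. For $\sg\in2^q$ write
\[ t_\sg^j=\sum_{a=j}^q\sg(a)i_ae_{n_a},\qquad t^{q+1}_\sg=0,\qquad
t_\sg=t^1_\sg,\qquad h_j=u_{n_j,i_j}. \]
Given $i_{j+1},\dots,i_q$, consider the pairs
\[ (f_b,t_\sg^{j+1}+w_b),\quad(f'_b,t_\sg^{j+1}+w_b),\quad(h_a,t_\sg^{j+1})
\qquad(b\leq r,\ j<a\leq q,\ \sg\in2^q). \]
They belong to $I_{n_j}\times\Omega_{n_j+1}$, and there are at most $n_j$ of them. Let
$i_j$ be distributed according to a vector $\lambda$ which (H2) provides for this list.
Thus replacing $t_\sg^{j+1}$ by $t_\sg^j$ changes the conditional expectation of each of
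the listed evaluations by at most $\delta_{n_j}$. Summing over $j$, we get for every $\sg$
\[ \mathbb{E}\,G_b(t_\sg)\geq G_b(0)-2\delta\geq g_b-1/m. \]

Call an outcome \emph{good} if $G_b(t_\sg)\geq g_b-\eta'$ for all $b$ and all $\sg$. By
Lemma \ref{conc}, the outcomes that are not good have probability at most
$2^q\eta'\leq\ee/8$.

Let $\sg^{j,0}$ and $\sg^{j,1}$ be $\sg$ with its $j$-th coordinate set to $0$ and $1$,
and put
\[ \Delta_j=2^{-q}\sum_{\sg\in2^q}\big(h_j(t_{\sg^{j,1}})-h_j(t_{\sg^{j,0}})\big),
\qquad\Delta=\frac1q\sum_{j=1}^q\Delta_j. \]
By (H1), $h_j(t^j_{\sg^{j,1}})-h_j(t^j_{\sg^{j,0}})\geq\ee$. The subsequent choices of
$i_{j-1},\dots,i_1$ lower the expectation of this difference by at most $2\delta$. Hence
$\mathbb{E}\Delta\geq3\ee/4$. Since $|\Delta|\leq2$, there is a good outcome with
$\Delta\geq\ee/2$. Fix one.
\medskip

\noindent\textbf{Step 4. The new block.} As $\Delta_j\leq2$ for all $j$, at least
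$\ee q/8\geq N$ indices $j$ satisfy $\Delta_j\geq\ee/4$. Let $j<j'$ be two of them. By
(\ref{osc}), changing $\sg(j')$ changes $h_j(t_\sg)$ by at most $\ee/160$. Therefore
\[ 2^{-q}\sum_\sg|h_{j'}(t_\sg)-h_j(t_\sg)|\geq
\frac12\Big(\Delta_{j'}-\frac{\ee}{160}\Big)\geq\frac{\ee}{10}. \]
Lemma \ref{shatter} gives $\ff=(h_{j_1},\dots,h_{j_p})$ and points $\sg_\tau\in2^q$ such
that $t_{\sg_\tau}\in R^{\ee/40}_{n_*}[\ff,\tau]$ for all $\tau\in2^p$. By (\ref{osc}),
and since $\ee/40-2\ee/160=\theta$, we have
\[ t_{\sg_\tau}+\Omega_{n'}\subseteq\Omega_{n_*}\cap R^\theta_{n_*}[\ff,\tau]. \]
The outcome is good, so $G_b(t_{\sg_\tau})-2\delta\geq g_b-\eta$ for all $b$ and $\tau$.
By transfer from (\ref{copies}), the family (\ref{goal}) is $\gamma$-large. This finishes
the proof of Theorem \ref{product}. \qed


\section{Pointwise renormings and Borel structures}

\subsection{Slices determined by finitely many points}

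We return to the setting of \S 2.2 and fix $\ee>0$. Let $x\in A\subseteq B$ and $m\geq1$.
We say that $x$ is \emph{$m$-dented in $A$} if there are $k_1,\dots,k_m\in M$ and reals
$a_1,\dots,a_m$ with $\sum_j|a_j|\leq1$ such that
\[ \sum_{j=1}^ma_j\big(x(k_j)-y(k_j)\big)\geq\frac1m
\qquad\text{for all }y\in A\text{ with }\|y-x\|_\infty>\ee. \]
The set $A$ is \emph{dented} if, for some $m$, all its points are $m$-dented in $A$.

\begin{prop}
\label{dent} The ball $B$ is a countable union of dented sets.
\end{prop}

We first describe what happens at a point that is not dented. A finite union $O$ of open
rational cubes in $\rr^l$ is \emph{$m$-balanced} if for any
$v^1,\dots,v^m\in\overline O$ there is a probability vector $\lambda$ with
$|\langle\lambda,v^j\rangle|\leq3/m$ for all $j$. There are only countably many such sets.

\begin{lem}
\label{edge} If $x\in A$ is not $m$-dented in $A$, then there are $l\geq1$, points
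$y_1,\dots,y_l\in A$ with $\|y_i-x\|_\infty>\ee$, and an $m$-balanced set
$O\subseteq\rr^l$ which contains $(y_i(k)-x(k))_{i=1}^l$ for every $k\in M$.
\end{lem}

\begin{proof}
Let $k_1,\dots,k_m\in M$. By the separation theorem in $\rr^m$, some convex combination of
points $y\in A$ with $\|y-x\|_\infty>\ee$ differs from $x$ by less than $1/m$ at every
$k_j$. The same combination works on a neighborhood of $(k_1,\dots,k_m)$. By compactness
of $M^m$, finitely many points $y_1,\dots,y_l$ suffice for all $m$-tuples.

Cover the compact set $\{(y_i(k)-x(k))_i:k\in M\}$ by finitely many open rational cubes of
side at most $2/m$, each of which meets it. Their union is $m$-balanced.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dent}]
Now call a set small if it is covered by countably many dented sets, and assume that $B$
is not small. For $\psi:T_n\to B$, $j<n$ and $s\in\prod_{j<a<n}\{0,\dots,l_a\}$, define a
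continuous map $v^\psi_{j,s}:K\to\rr^{l_j}$ by
\[ v^\psi_{j,s}(k)=\big(\tilde\psi((0^j)\con i\con s)(k)
-\tilde\psi((0^j)\con0\con s)(k)\big)_{i=1}^{l_j}, \]
where $0^j$ is the sequence of $j$ zeros. We construct integers $l_n$, a scheme
$(\Psi_n)_n$, $(n+1)$-balanced sets $O_n\subseteq\rr^{l_n}$, points $d_{n,i}\in D$ and
signs $\epsilon_{n,i}$ $(1\leq i\leq l_n)$, such that the following hold.
\begin{enumerate}
\item[(P1)] The set $A_n=\{\psi(0^n):\psi\in\Psi_n\}$ is not small.
\item[(P2)] $v^\psi_{j,s}(L)\subseteq O_j$ for all $\psi\in\Psi_n$, $j<n$ and $s$.
\item[(P3)] $v^\psi_{j,s}(d_{n,i})\in O_j$ for all $\psi\in\Psi_{n+1}$, $j\leq n$, $s$
and $i$.
\item[(P4)] $\epsilon_{n,i}\big(\tilde\psi_i(0^n)-\tilde\psi_0(0^n)\big)(d_{n,i})>\ee$
for all $\psi\in\Psi_{n+1}$ and $i$.
\end{enumerate}

Let $\Psi_0$ consist of all maps $T_0\to B$. Suppose that $\Psi_n$ has been constructed.
The points which are $(n+1)$-dented in $A_n$ form a dented set, so the remaining points of
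$A_n$ form a set that is not small. For each remaining point $x$, take $y_1,\dots,y_l$ and
$O$ from Lemma \ref{edge}. Choose $\psi_0,\dots,\psi_l\in\Psi_n$ with $\psi_0(0^n)=x$ and
$\psi_i(0^n)=y_i$ for $i\geq1$. Glue them into a map $\psi$ on $T_n\times\{0,\dots,l\}$.

With $O_n=O$, the map $\psi$ satisfies (P2) for $n+1$. Hence the set of $k\in K$ such that
$v^\psi_{j,s}(k)\in O_j$ for all $j\leq n$ and all $s$ is an open set containing $L$. For
each $i$ it contains a point at which $|\tilde y_i-\tilde x|>\ee$, and so it contains such
a point $d_i\in D$. Let $\epsilon_i$ be the sign of $(\tilde y_i-\tilde x)(d_i)$.

There are only countably many possibilities for $l$, $O$, $(d_i)_i$, $(\epsilon_i)_i$ and
the sequences $c(\psi(t))|(n+1)$. One possibility occurs for a set of points $x$ that is
not small. It determines $l_n$, $O_n$, $d_{n,i}$ and $\epsilon_{n,i}$, and the
corresponding maps $\psi$ form $\Psi_{n+1}$. This completes the construction.

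Let $(f_d)_{d\in D}$ be given by Lemma \ref{scheme}, and put
$u_{n,i}=\epsilon_{n,i}f_{d_{n,i}}$. By (P4) and Lemma \ref{scheme}(2), condition (H1)
holds. In the same way, (P3) gives
\[ \big(f_{d_{n,i}}(z+i'e_j)-f_{d_{n,i}}(z)\big)_{i'=1}^{l_j}\in\overline O_j
\qquad\text{for }j\leq n\text{ and }z\in\Omega_{j+1}. \]
Since $O_j$ is $(j+1)$-balanced, (H2) holds with $\delta_j=3/(j+1)$. Theorem \ref{product}
now contradicts Lemma \ref{scheme}(1).
\end{proof}

\subsection{Proof of Theorem \ref{C} and its corollaries}

\begin{proof}[Proof of Theorem \ref{C}]
Let $F$ be the linear span of the point evaluations. It is norming, and
$\sg(C(M),F)=\tau_p$. Suppose that $x$ is $m$-dented in $A$, as witnessed by
$\mu=\sum_ja_j\delta_{k_j}$. The half-space $\{y:\mu(y)>\mu(x)-1/m\}$ contains $x$ and
meets $A$ in a set of diameter at most $2\ee$.

We have $C(M)=\bigcup_nnB$, and Proposition \ref{dent} holds for every $\ee>0$. After
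rescaling, the hypothesis of (R5) is satisfied. We obtain an equivalent $\tau_p$-lower
semicontinuous LUR norm $|\cdot|$.

If a net $(y_a)$ converges pointwise to $y$ and $|y_a|\to|y|$, then lower semicontinuity
gives $|y_a+y|\to2|y|$. Hence $y_a\to y$ in norm. In particular, the norm is
$\tau_p$-Kadec.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The deduction is standard. By the preceding paragraph, $y\mapsto(y,|y|)$ is a homeomorphic
embedding of $(C(M),|\cdot|)$ into $(C(M),\tau_p)\times\rr$. So every norm open set has
the form
\[ \bigcup_JW_J\cap\{y:|y|\in J\}, \]
where $J$ runs over the rational open intervals and each $W_J$ is $\tau_p$-open. Such a set
is $\tau_p$-Borel, because $|\cdot|$ is lower semicontinuous. This proves (a).

The same representation for the set $\{(y,k):y(k)>a\}$ shows that evaluation is Borel on
$(C(M),\tau_p)\times M$. A separately continuous function on $T\times M$ corresponds to a
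continuous map $h:T\to(C(M),\tau_p)$, and so it is Borel. If $T$ is Baire, the lower
semicontinuous function $t\mapsto|h(t)|$ is continuous at the points of a dense $G_\delta$
set. At these points $h$ is norm continuous. This proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
Suppose that $X$ does not contain $\ell_1$ and that $E$ is a quotient of $X^*$. As in
\S 3.3, $(B_{E^*},w^*)\in\sss$. The space $E$ embeds isometrically into $C(B_{E^*})$, so
it has an equivalent LUR norm by Theorem \ref{C}. LUR norms are Kadec. Finally, if $X$
contains $\ell_1$, then $\ell_\infty$ is a quotient of $X^*$, and $\ell_\infty$ has no
equivalent Kadec norm \cite[II.7]{DGZ}.
\end{proof}

Every space satisfying the conditions of Theorem \ref{B} is weak Asplund (see \cite{Fa}).
We have not been able to decide the converse.
\medskip

\noindent\textit{Problem.} Let $X$ be a separable Banach space such that $X^*$ is weak
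Asplund. Does $X^*$ have an equivalent G\^{a}teaux smooth norm?


\end{document}
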